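# Almost everywhere transparency and global stability in three-dimensional geometric optics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quadratic hyperbolic systems with dispersion in three space dimensions. The scaling is the one in which Lu and Zhang proved stability of WKB solutions up to times $O(1/\varepsilon)$ under a partially strong transparency condition. For non-degenerate dispersion and localized Gevrey data of size $O(1)$, we prove stability for exponentially long times without that condition. Stability holds for all times if the space-time resonances are transparent at almost every group velocity. The system may be quasilinear and anisotropic, and its resonances may be degenerate. In particular, small solutions of quadratic Klein–Gordon systems with arbitrary masses and anisotropic speeds are global. An example shows that, without the almost everywhere condition, blow-up can occur at an exponentially large time. The same argument proves small data blow-up for the three-dimensional Schrödinger equation with nonlinearity $|z|^2$.

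**Keywords:** transparency, space-time resonance, global existence, singular localization, non-relativistic limit, blow-up.

## 1 Introduction

This paper concerns the lifespan and the large time behavior of solutions to
$$
\partial_tU+\frac1\varepsilon A(\partial_x)U+\frac1{\varepsilon^2}A_0U=B_0(U,U)+\varepsilon\sum_{\nu=1}^3B_\nu(U)\partial_\nu U,\qquad U(0)=\psi^\varepsilon. \tag{1.1}
$$
The unknown is $U:\mathbb R_+\times\mathbb R^3\to\mathbb R^N$. The operator $A(\partial_x)=\sum A_\nu\partial_\nu$ has real symmetric coefficients, and $A_0$ is real and skew-symmetric. The map $B_0$ is symmetric and bilinear, and the real matrices $B_\nu(U)$ are linear in $U$. The data have size $O(1)$ as $\varepsilon\to0$.

### 1.1 Setting and background

The energy method solves (1.1) for times $O(1)$. To go further, Joly, Métivier and Rauch [JMR] introduced the strong transparency condition, which bounds each interaction coefficient by the corresponding phase.

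Lu and Zhang [LZ] studied (1.1) with $B_\nu=0$, assuming only a bound by a power $\alpha\in(0,1]$ of the phase; see also [CEGT]. By localizing in shrinking neighborhoods of the resonances, they reached times $\varepsilon^{-\alpha}$, and $\varepsilon^{-\min(2\alpha,1)}$ under a further assumption. In a related scaling, non-transparent resonances can destroy WKB solutions [LT]. This leaves the question of how long the solution can be followed, and how much transparency is needed.

More is known for particular equations. The non-relativistic limit of the cubic Klein–Gordon equation is treated on times $O(1/\varepsilon)$ in [BLZ], and uniformly in time in [N, LW]. Lu and Zheng [LZh] obtained uniform estimates for the quadratic Klein–Gordon–Schrödinger system in dimensions $d\ge4$. The uniform results use Strichartz estimates, which close for quadratic nonlinearities only when $d\ge4$.

In dimension three the quadratic power is the Strauss exponent [St], and resonances matter even for $\varepsilon=1$ and small data. The Klein–Gordon equation was treated by Klainerman [K] and Shatah [Sh]. Following the space-time resonance method [GMS], systems with several speeds were treated by Germain [G] and Ionescu–Pausader [IP] under restrictions on the parameters, and by Deng [D] for all masses and speeds. These works use radial dispersion relations. Moreover, the data in (1.1) are large in their norms: after rescaling to $\varepsilon=1$, the $L^1$ norm is of order $1/\varepsilon$.

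We give a condition for global stability that requires no symmetry and no description of the resonant set. We also show that it cannot be dropped.

### 1.2 Assumptions and main results

#### 1.2.1 Spectral decomposition and dispersion

Put $\mathcal A(\xi)=A(\xi)+A_0/i$ and
$$
B(V,V')=B_0(V,V')+\tfrac12\sum_\nu\big(B_\nu(V)\partial_\nu V'+B_\nu(V')\partial_\nu V\big).
$$
Let $B[\eta,\zeta]$ be the symbol of $B$ at input frequencies $\eta,\zeta$.

**Assumption 1.1.**

(a) There is a smooth spectral decomposition $\mathcal A=\sum_j\lambda_j\Pi_j$. The functions $\lambda_j$ are distinct and belong to the symbol class $S^1$, and $\Pi_j\in S^0$.

(b) There is a set $\mathcal J$ of indices such that $\det\nabla^2\lambda_j$ never vanishes for $j\in\mathcal J$, and $\Pi_l(\eta+\zeta)B[\eta,\zeta]\equiv0$ for $l\notin\mathcal J$.

(c) For $V$ near $0$ there is a smooth symmetric matrix $\mathsf S(V)$, with $\mathsf S(0)=\mathrm{Id}$, such that all $\mathsf S(V)(A_\nu-B_\nu(V))$ are symmetric.

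Part (c) is automatic for semilinear systems. Branches outside $\mathcal J$ represent constraints, such as the zero eigenvalue of a Klein–Gordon equation in first order form. We write $\Pi=\sum_{j\in\mathcal J}\Pi_j$.

#### 1.2.2 Initial data

Fix $\sigma\in(0,1/8]$, as small as desired. Let $\mathcal G$ be the Fréchet space of functions such that
$$
\sup_\xi e^{m\langle\xi\rangle^\sigma}|\partial^\beta\widehat\psi(\xi)|<\infty\qquad\text{for all }m,\beta .
$$
It contains Gaussians and all compactly supported functions of Gevrey order less than $1/\sigma$.

**Assumption 1.2.** The data $\psi^\varepsilon$ are real, bounded in $\mathcal G$, and satisfy $\Pi(\varepsilon D)\psi^\varepsilon=\psi^\varepsilon$. There is $\mathcal J_0\subset\mathcal J$ such that $\varepsilon^{-1}\Pi_j(\varepsilon D)\psi^\varepsilon$ is bounded in $\mathcal G$ for $j\notin\mathcal J_0$, and
$$
\Pi_l(0)B_0\big(\Pi_i(0)\,\cdot\,,\Pi_j(0)\,\cdot\,\big)=0\quad\text{if } i,j\in\mathcal J_0\text{ and }\lambda_l(0)=\lambda_i(0)+\lambda_j(0). \tag{1.2}
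$$

The conditions involving $\mathcal J_0$ correspond to polarization and weak transparency, Conditions 1 and 3 of [LZ]. They make the leading WKB equation linear.

#### 1.2.3 Almost everywhere transparency

For $i,j,l\in\mathcal J$, define the phase and the interaction coefficient by
$$
\Phi(\eta,\zeta)=\lambda_l(\eta+\zeta)-\lambda_i(\eta)-\lambda_j(\zeta),\qquad
b(\eta,\zeta)=\Pi_l(\eta+\zeta)B[\eta,\zeta]\big(\Pi_i(\eta)\,\cdot\,,\Pi_j(\zeta)\,\cdot\,\big).
$$
We call a velocity $v\in\mathbb R^3$ *opaque* if, for some $i,j,l,\eta,\zeta$,
$$
\nabla\lambda_i(\eta)=\nabla\lambda_j(\zeta)=v\ne\nabla\lambda_l(\eta+\zeta),\qquad\Phi(\eta,\zeta)=0,\qquad b(\eta,\zeta)\neq0 .
$$
Thus two waves travelling together at velocity $v$ resonantly emit a third wave that leaves them.

**Assumption 1.3.** The set of opaque velocities has Lebesgue measure zero.

#### 1.2.4 Main results

Let $U_L=e^{-it\mathcal A(\varepsilon D)/\varepsilon^2}\psi^\varepsilon$ be the linear solution.

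**Theorem 1.4.** *Under Assumptions 1.1 and 1.2 there are $c,\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$, the smooth solution of (1.1) exists on $[0,\exp(\varepsilon^{-c})]$. On this interval, for every $s$,*
$$
\|U(t)-U_L(t)\|_{H^s}\le C_s\,\varepsilon . \tag{1.3}
$$
*If Assumption 1.3 also holds, the solution is global and (1.3) holds for all $t\ge0$. Moreover, $\int_0^\infty\|U\|_{L^\infty}dt\le C$, and $U$ scatters to a linear solution in every $H^s$.*

**Theorem 1.5.** *Let $\varepsilon=1$, and let Assumptions 1.1 and 1.3 hold. Let $\psi=\Pi(D)\psi$ be real and range over a bounded subset of $\mathcal G$. For all sufficiently small $\mu>0$, the solution with datum $\mu\psi$ is global and scatters in every $H^s$.*

Section 7 verifies Assumption 1.3 for Klein–Gordon systems with arbitrary masses, anisotropic speeds and quadratic coefficients. To our knowledge, global existence in this generality is new even for small data.

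For the necessity of Assumption 1.3, consider a real field $u$ and a complex field $z$ satisfying
$$
\varepsilon^2\partial_t^2u-\Delta u+9\varepsilon^{-2}u=0,\qquad
\varepsilon^2\partial_t^2z-2i\partial_tz-\Delta z=|z|^2+\varepsilon^2|\nabla u|^2 . \tag{1.4}
$$

**Theorem 1.6.**

*(i) Let $u(0)=u_0\in\mathcal G\setminus\{0\}$, and let all other data in (1.4) vanish. The system has the semilinear form (1.1), satisfies Assumptions 1.1 and 1.2, and is strongly transparent in the sense of [LZ]. For small $\varepsilon$, its lifespan satisfies*
$$
\exp(\varepsilon^{-c})\le T_\varepsilon\le\exp(C\varepsilon^{-2}).
$$

*(ii) Let $\psi\in L^1\cap L^2(\mathbb R^3)$ be nonzero. For small $\mu>0$, the $L^2$ solution of*
$$
2i\partial_tz+\Delta z+|z|^2=0,\qquad z(0)=\mu\psi,
$$
*has lifespan at most $\exp(C_\psi\mu^{-2})$.*

The equation in (ii) is the quadratic case left aside in [GMS]. Almost global existence is known [GH], as is global existence when the nonlinearity vanishes at zero output frequency [W]. Blow-up is known for slowly decaying data [II], and scattering fails below the Strauss exponent [MS]. We are not aware of an earlier blow-up result for this equation with small Schwartz data.

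**Remark 1.7.** Expanding $\lambda_j(\varepsilon\xi)$ to second order turns $U_L$ into the leading WKB term, with error $O(\varepsilon(1+t))$. The error is $O(\varepsilon+\varepsilon^2t)$ if the third derivatives vanish at $0$. An approximation uniform in time must retain the exact dispersion.

Our theorems do not contain those of [LZ] or [D], which allow finite regularity. The theorem of [LZ] also allows every dimension and needs neither dispersion nor spatial decay.

### 1.3 Structure of the paper

Section 2 relates Assumption 1.3 to partially strong transparency and describes the method. Section 3 contains the linear and bilinear estimates, and Section 4 the perturbed system and its energy estimates. Sections 5 and 6 prove Theorems 1.4 and 1.5. Section 7 treats Klein–Gordon systems and proves Theorem 1.6.

We write $\|\cdot\|_p$ for the $L^p(\mathbb R^3)$ norm. In Sections 2–6, an exponent denoted by $C$ depends only on the system and $\sigma$. Implicit constants may also depend on bounds for the data, but not on $\varepsilon$, $\mu$ or time.

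## 2 Transparency conditions and resonances

### 2.1 From almost everywhere to partially strong transparency

We use the following facts from [BCR, Chapters 2 and 8].

* A continuous semialgebraic function on a closed semialgebraic set has polynomial growth.
* If $g,h$ are two such functions and $h$ vanishes wherever $g$ does, then $|h|^m\lesssim\langle\cdot\rangle^C|g|$ for some $m$. This is Łojasiewicz's inequality.
* In a semialgebraic family of sets, the number of connected components is bounded.
* Smooth semialgebraic functions are analytic.

Each $\lambda_j$ is a continuous root of a monic polynomial with polynomial coefficients. It is therefore semialgebraic, and hence analytic. The eigenvalues differ on a dense open set, where Lagrange interpolation gives $\Pi_j$. So the $\Pi_j$ are semialgebraic too.

For $i,j\in\mathcal J$, put $\Sigma=\{(\eta,\zeta):\nabla\lambda_i(\eta)=\nabla\lambda_j(\zeta)\}$.

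**Lemma 2.1.** *Under Assumptions 1.1 and 1.3, there are $\alpha\in(0,1]$ and a function $\varpi\ge0$ with $\int_{|\eta|\le\Lambda}\varpi^2\lesssim\Lambda^3$ for $\Lambda\ge2$, such that for almost every $\eta$,*
$$
|\nabla_\zeta\Phi|\,|b|\lesssim\langle(\eta,\zeta)\rangle^C\,\varpi(\eta)\,|\Phi|^\alpha\qquad\text{whenever }(\eta,\zeta)\in\Sigma. \tag{2.1}
$$

*Proof.* Let $q=|\nabla_\zeta\Phi||b|$. Since $\nabla\lambda_i$ is a local diffeomorphism, the projection of $\Sigma\cap\{\Phi=0,\ q\ne0\}$ to the $\eta$ variable is a null set. It is semialgebraic, so a nonzero polynomial $P(\eta)$ vanishes on it.

Łojasiewicz's inequality gives $q|P|\lesssim\langle\cdot\rangle^C|\Phi|^{1/m}$ on $\Sigma$. Take a geometric mean with the bound $q\lesssim\langle\cdot\rangle$. This gives (2.1) with $\varpi=|P|^{-\vartheta}$ and $\alpha=\vartheta/m$, for any $\vartheta\in(0,1)$.

Choose $2\vartheta\deg P<1$. After a rotation, $P$ is a constant times a monic polynomial in $\eta_1$. Factoring it and applying Hölder's inequality in $\eta_1$ gives the bound on $\varpi$. ∎

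### 2.2 The method

Let $a_k$ be the size of the wave emitted by the nonlinearity during $[2^k,2^{k+1}]$, measured with the critical spatial weight $|x|^{1/2}$. A bilinear estimate that uses no transparency controls $a_k$ with a loss polynomial in $k$. This gives an exponentially long lifespan.

For global existence we sort the incoming waves by their time of emission. At time $T=2^k$, waves emitted before a small power of $T$ are well localized. For them, (2.1) and singular localization gain a power of $T$. The only interactions without a power gain involve two waves both emitted late. Schematically,
$$
a_k\lesssim2^{-\kappa k}+k^C\Big(\sum_{\delta k\le k'\le k}a_{k'}\Big)^2 .
$$
This propagates decay by a large power of $k$, however small $\kappa$ and $\delta$ are. Gevrey regularity restricts the relevant frequencies to $|\xi|\le k^C$, so derivative losses are harmless.

## 3 Linear and bilinear estimates

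In Sections 3–6, $\mathcal A$, $\Pi$ and $\Pi_j$ also denote the Fourier multipliers with $\varepsilon=1$.

Fix $\chi\in C_c^\infty((-1,1)^3)$ with $\sum_{n\in\mathbb Z^3}\chi(\cdot-n)=1$. For a norm $Y$, set
$$
P_n=\chi(D-n),\qquad w_n=e^{\langle n\rangle^\sigma},\qquad|u|_Y=\sum_nw_n\|P_nu\|_Y .
$$
Concavity gives
$$
\langle p+q\rangle^\sigma\le\langle q\rangle^\sigma+\sigma\langle p\rangle^\sigma\qquad(|p|\le|q|). \tag{3.1}
$$
The function $P_n(P_pu\,P_qu')$ vanishes unless $|n-p-q|\lesssim1$, in which case $w_n\lesssim w_pw_q$.

The notation $\mathsf m(D)$ stands for any multiplier whose symbol is bounded with all derivatives. The operators $P_n\mathsf m(D)$ are bounded on polynomially weighted $L^p$ spaces, uniformly in $n$.

Finally, $\chi_0$ is a smooth even function, nonincreasing on $\mathbb R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

### 3.1 Dispersion

**Lemma 3.1.** *Let $i,j\in\mathcal J$ and $\Lambda\ge2$, and let $\widehat g$ be supported in $|\xi|\le\Lambda$.*

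*(i) We have $\|e^{-it\lambda_j(D)}g\|_\infty\lesssim\Lambda^C|t|^{-3/2}\|g\|_1$.*

*(ii) If $|\nabla\lambda_j-v|\le2\rho$ on the support of $\widehat g$, then $\|e^{-it\lambda_j(D)}g\|_{L^2_tL^\infty_x}\lesssim\Lambda^C\rho^{1/2}\|g\|_2$.*

*(iii) Let $a(\eta,\zeta)$ be supported in $|\eta|,|\zeta|\le\Lambda$. Put $a^\sharp(\eta)=\sup\{|a(\eta,\zeta)|:(\eta,\zeta)\in\Sigma\}$, with $\sup\emptyset=0$. For $t\ge1$,*
$$
\Big\|\int(e^{it\Phi}a)(\eta,\xi-\eta)\,d\eta\Big\|_{L^2_\xi}\lesssim\Lambda^Ct^{-3/2}\big(\|a^\sharp\|_2+t^{-1}\|a\|_{C^8}\big).
$$

*Proof.* The inverse Hessian of $\lambda_j$ is continuous and semialgebraic, so it is $O(\Lambda^C)$ on $|\xi|\le2\Lambda$. Let $H$ be the Hessian at a point $\xi_0$ of this ball. Substitute $\xi=\xi_0+\vartheta|H|^{-1/2}y$, where $\vartheta$ is a large negative power of $\Lambda$. Then $\lambda_j$ becomes an affine function plus
$$
\vartheta^2\Big(\tfrac12\sum\pm y_\nu^2+e(y)\Big),
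$$
with $e$ small in $C^\infty(|y|\le4)$.

The ball is covered by $O(\Lambda^C)$ such charts. In each, $\nabla\lambda_j$ has an $O(\Lambda^C)$-Lipschitz inverse, and stationary phase [H, Section 7.7] applies uniformly with parameter $\vartheta^2t$. This proves (i).

In (ii), the support of $\widehat g$ is consequently covered by $O(\Lambda^C)$ balls of radius $\min(\rho,1)$. For each ball, the $TT^*$ kernel is bounded by $\Lambda^C\min(\rho^3,|t|^{-3/2})$. Its time integral is $O(\Lambda^C\rho)$, which proves (ii).

By Plancherel, the left side of (iii) is a constant times the $L^2_x$ norm of
$$
K(t,x)=\iint e^{ix\cdot(\eta+\zeta)-it(\lambda_i(\eta)+\lambda_j(\zeta))}a\,d\eta\,d\zeta .
$$
The critical points satisfy $\nabla\lambda_i(\eta)=\nabla\lambda_j(\zeta)=x/t$. They are non-degenerate, and each product of charts contains at most one. Stationary phase in six variables gives
$$
|K|\lesssim\Lambda^C\Big(t^{-3}\sum_{\rm critical\ points}|a|+t^{-4}\|a\|_{C^8}\Big).
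$$
On $|x|\lesssim t$, square and integrate, substituting $x=t\nabla\lambda_i(\eta)$ in the first term. On $|x|\gg t$, integration by parts gives $|K|\lesssim\Lambda^C|x|^{-4}\|a\|_{C^4}$. ∎

From now on $T=2^k$ with $k\ge1$. Part (i) and the identity $xe^{-it\lambda(D)}=e^{-it\lambda(D)}(x+t\nabla\lambda(D))$ give
$$
\|\langle x/T\rangle e^{-it\mathcal A}\Pi P_ng\|_\infty\lesssim\langle n\rangle^CT^{-3/2}\|\langle x\rangle^3P_ng\|_2,\qquad t\in[T,2T]. \tag{3.2}
$$

### 3.2 Emission from a tube

We measure emitted waves by
$$
\|g\|_T=\sup_{R\ge0}(R+T^{1/2})^{1/2}\|g\|_{L^2(|x|\ge R)}.
$$
Then
$$
T^{1/4}\|g\|_2\le\|g\|_T\lesssim T^{1/4}\|g\|_2+\|g\|_2^{1/2}\|xg\|_2^{1/2}. \tag{3.3}
$$
For a source $F$ on $[T,2T]\times\mathbb R^3$, define
$$
[F]_T=\sup\Big(\sum_I\Big\|\int_Ie^{it\mathcal A}\Pi F\,dt\Big\|_T^2\Big)^{1/2},\qquad\mathcal N_T(F)=\sum_nw_n[P_nF]_T .
$$
The supremum is over finite families of disjoint intervals $I\subset[T,2T]$. Since group velocities are bounded,
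$$
[F]_T\le\int_T^{2T}\|e^{it\mathcal A}\Pi F\|_T\,dt,\qquad\|e^{it\mathcal A}\Pi F\|_T\lesssim T^{1/2}\|\langle x/T\rangle F\|_2 . \tag{3.4}
$$

**Lemma 3.2.** *For every $v\in\mathbb R^3$ and $r\ge T^{1/2}$,*
$$
[\mathsf m(D)F]_T\lesssim(Tr)^{1/2}\big\|\langle(x-vt)/r\rangle F\big\|_{L^2_{t,x}} .
$$

*Proof.* The multipliers $\Pi_l\mathsf m(D)$ are bounded for the norm on the right. It therefore suffices to consider one branch. Put
$$
\Theta(\xi)=\lambda_l(\xi)-v\cdot\xi,\qquad\widetilde F(t,y)=F(t,y+vt),\qquad G=\int_Ie^{it\Theta(D)}\widetilde F\,dt .
$$
Let $m_I=\|\langle y/r\rangle\widetilde F\|_{L^2(I\times\mathbb R^3)}$. We show that $\|G\|_T\lesssim(Tr)^{1/2}m_I$; summing squares then gives the lemma.

We first recall the local smoothing argument of [KPV]. On a line parallel to the $\xi_\nu$ axis, $\Theta$ has a bounded number of intervals of strict monotonicity, uniformly in the line and in $v$. Use $\Theta$ as integration variable on each interval and apply Plancherel. This gives
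$$
\sup_{y_\nu}\big\||\partial_\nu\Theta(D)|^{1/2}e^{-it\Theta(D)}g\big\|_{L^2_{t,y'}}\lesssim\|g\|_2,
$$
where $y'$ denotes the other two coordinates. Integrate the square against $\langle y_\nu/r\rangle^{-2}$, dualize, and sum over $\nu$:
$$
\big\||\nabla\Theta(D)|^{1/2}G\big\|_2\lesssim r^{1/2}m_I. \tag{3.5}
$$

For $R\le r$, the bound $\|G\|_2\le T^{1/2}m_I$ suffices. For $R>r$, set $\theta=\chi_0(T|\nabla\Theta|/R)$. By (3.5),
$$
\|(1-\theta(D))G\|_2\lesssim(Tr/R)^{1/2}m_I .
$$
Now differentiate $\theta\widehat G$ in $\xi$. Since $|\nabla\theta|\lesssim T/R\le r$, derivatives of $\theta$ and of the source contribute $O(T^{1/2}rm_I)$. The derivative of the exponential produces $t\theta\nabla\Theta$. By (3.5), applied to $t\widetilde F$, it contributes $O((R/T)^{1/2}r^{1/2}Tm_I)$. Hence
$$
\|x\,\theta(D)G\|_2\lesssim(TrR)^{1/2}m_I .
$$
Divide by $R$ to estimate this part on $|x|\ge R$. ∎

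### 3.3 A critical bilinear estimate

As in [IP], we split profiles dyadically in space. For dyadic $R\ge1$, let $\mathbf 1_R$ be the indicator of $R\le\langle x\rangle<2R$, and put
$$
\|g\|_{\mathcal Z}=\sum_RR^{1/2}\|\mathbf 1_Rg\|_2\lesssim\|g\|_2^{1/2}\|\langle x\rangle g\|_2^{1/2}.
$$

Given $R$, set $r=\max(R,T/R)$. Partition velocity space into dyadic cubes $Q$ of side $r/T$, and let
$$
\Gamma_Q=\{(t,x):T\le t\le2T,\ x/t\in Q\}.
$$
Define
$$
\|u\|_{T,R}^2=\sum_Q\|u\|_{L^\infty_tL^2_x(\Gamma_Q)}^2+\frac{Tr}{R^2}\sum_Q\|u\|_{L^2_tL^\infty_x(\Gamma_Q)}^2,
\qquad
\|u\|_{\mathcal X_T}=\inf_{u=\sum u_R}\sum_RR^{1/2}\|u_R\|_{T,R}.
$$

**Lemma 3.3.** *We have*
$$
\|u\|_{L^1_tL^\infty_x}\le\|u\|_{\mathcal X_T},\qquad[\mathsf m(D)(uu')]_T\lesssim\|u\|_{\mathcal X_T}\|u'\|_{\mathcal X_T}.
$$

*Proof.* Cauchy–Schwarz in time gives $\|u_R\|_{L^1L^\infty}\le Rr^{-1/2}\|u_R\|_{T,R}$. Since $r\ge R$, the first bound follows.

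For the second, take pieces with indices $R_1\le R_2$ and widths $r_1,r_2$. Use the partition of width $r=\max(r_1,r_2)$. Passing to coarser cubes does not increase either sum over $Q$. On $\Gamma_Q$ we have $|x-vt|\lesssim r$ for $v\in Q$. Lemma 3.2 and Hölder's inequality give
$$
[\mathsf m(D)(u_{R_1}u'_{R_2})]_T\lesssim(Tr)^{1/2}\sum_Q\|u_{R_1}\|_{L^2L^\infty(\Gamma_Q)}\|u'_{R_2}\|_{L^\infty L^2(\Gamma_Q)}
\le R_1\Big(\frac r{r_1}\Big)^{1/2}\|u_{R_1}\|_{T,R_1}\|u'_{R_2}\|_{T,R_2}.
$$
Since $r/r_1\le R_2/R_1$, the prefactor is at most $(R_1R_2)^{1/2}$. ∎

**Lemma 3.4.** *Let $\widetilde P_n$ be a smooth cutoff to $|\xi-n|\lesssim1$. If $g$ is supported in $|x|\le2R$, then*
$$
\|e^{-it\mathcal A}\Pi\widetilde P_ng\|_{T,R}\lesssim\langle n\rangle^C\|g\|_2 .
$$
*Consequently, for any $g$,*
$$
\|e^{-it\mathcal A}\Pi P_ng\|_{\mathcal X_T}\lesssim\langle n\rangle^C\|P_ng\|_{\mathcal Z}.
$$
*The same bounds hold for the gradients of these waves.*

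*Proof.* Fix $j\in\mathcal J$ and put $\rho=r/T$. Decompose the wave on this branch into
$$
u_z=e^{-it\lambda_j(D)}\theta_z(D)g,\qquad\theta_z=\chi(\rho^{-1}\nabla\lambda_j-z)\,\Pi_j\widetilde P_n,\qquad z\in\mathbb Z^3 .
$$
The supports of the $\theta_z$ have bounded overlap. Since $\rho^{-1}\le R$, we have $|\partial^\beta\theta_z|\lesssim R^{|\beta|}$.

Multiplication of $u_z$ by $y=(x-\rho zt)/r$ acts on $\theta_z\widehat g$ as
$$
\frac tT(\rho^{-1}\nabla\lambda_j-z)+\frac ir\nabla_\xi .
$$
Recall that $r\ge R$ and $\|\partial^\beta\widehat g\|_2\lesssim R^{|\beta|}\|g\|_2$. Thus, for $|\beta|\le4$, the function $y^\beta u_z$ is a bounded number of terms $(t/T)^me^{-it\lambda_j(D)}h_z$, where
$$
\operatorname{supp}\widehat h_z\subset\operatorname{supp}\theta_z,\qquad\sum_z\|\langle x/R\rangle^2h_z\|_2^2\lesssim\|g\|_2^2 .
$$

The $L^\infty L^2$ norm of each term is $O(\|h_z\|_2)$. If $R\le T^{1/2}$, Lemma 3.1(i) bounds its $L^2L^\infty$ norm by $\langle n\rangle^CT^{-1}R^{3/2}\|\langle x/R\rangle^2h_z\|_2$. If $R>T^{1/2}$, Lemma 3.1(ii) gives $\langle n\rangle^C\rho^{1/2}\|h_z\|_2$. In either case the factor involving $R,T$ equals $R(Tr)^{-1/2}$.

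If $Q=\rho(z'+[0,1)^3)$, then $\langle y\rangle\gtrsim\langle z-z'\rangle$ on $\Gamma_Q$. Young's inequality with the summable kernel $\langle z-z'\rangle^{-4}$ proves the first bound. The second follows by summing over $R$. A gradient costs a factor $\langle n\rangle$. ∎

The next lemma passes from free waves to Duhamel integrals. It uses the Rademacher–Menshov argument, familiar in this context from [HHK].

**Lemma 3.5.** *Suppose that $\|\langle x\rangle e^{it\mathcal A}\Pi P_nF\|_2\lesssim w_n^{-3}T^2$ on $[T,2T]$. Put $g(t)=\int_T^te^{is\mathcal A}\Pi P_nF\,ds$. Then*
$$
\|g(2T)\|_{\mathcal Z}+\langle n\rangle^{-C}\|(1,\nabla)e^{-it\mathcal A}g(t)\|_{\mathcal X_T}\lesssim k^2[P_nF]_T+w_n^{-3}T^{-1}.
$$

*Proof.* Divide $[T,2T]$ into $2^m$ equal intervals, and let $t_m(t)$ be the left endpoint of the one containing $t$. Then
$$
g(t)=\sum_{m\ge1}\big(g(t_m(t))-g(t_{m-1}(t))\big).
$$
The $m$-th term is a step function. Its nonzero values are increments $g(I)$ over distinct intervals of level $m$, and
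$$
R^{1/2}\Big(\sum_I\|\mathbf 1_Rg(I)\|_2^2\Big)^{1/2}\lesssim\min\big([P_nF]_T,\ w_n^{-3}T^3R^{-1/2}2^{-m/2}\big).
$$
The square of $\|\cdot\|_{T,R}$ is subadditive over disjoint time intervals, so we may apply Lemma 3.4 on each step. Use the first bound for the $O(k^2)$ pairs with $R,2^m\le T^{10}$, and the second for all other pairs. The case $m=0$ gives the $\mathcal Z$ bound. ∎

## 4 Perturbed system and energy estimates

### 4.1 The approximate solution

The function $V(t,x)=\varepsilon^2U(\varepsilon^2t,\varepsilon x)$ solves
$$
(\partial_t+i\mathcal A)V=B(V,V),\qquad\Pi V=V . \tag{4.1}
$$
We prove Theorems 1.4 and 1.5 together. For Theorem 1.4, put $\mu=\varepsilon$ and $L=1/\varepsilon$. For Theorem 1.5, put $L=1$, and take all the approximate solutions and residuals below to be zero.

A *packet* is a function $V'=e^{-it\lambda_j(D)}[L^{-2}\psi(\cdot/L)]$, with $j\in\mathcal J$ and $\psi$ in a bounded subset of $\mathcal G$. If a symbol $h$ has bounded derivatives of every positive order, then $L(h(D)-h(0))V'$ is again a packet.

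Set
$$
r(t)=L+t/L,\qquad\mathfrak p(t)=L^{-1/2}r(t)^{-3/2},\qquad\text{so that}\quad\int_0^\infty\mathfrak p\,dt=2 .
$$
For every $m$, a packet satisfies, with $v=\nabla\lambda_j(0)$,
$$
\sum_nw_n^m\|P_nV'\|_2\lesssim L^{-1/2},\qquad\sum_nw_n^m\Big\|\Big\langle\frac{x-vt}{r(t)}\Big\rangle P_nV'\Big\|_\infty\lesssim\mathfrak p(t). \tag{4.2}
$$
Indeed, its datum $g$ obeys $\|P_ng\|_1\lesssim Lw_n^{-m}$ and $\|\widehat{P_ng}\|_1\lesssim L^{-2}w_n^{-m}$ for all $m$. Lemma 3.1(i) gives the unweighted supremum bound. Multiplication by $x-vt$ acts on the datum as $x+t(\nabla\lambda_j(D)-v)$. This produces packet data multiplied by $L$ and $t/L$, which gives the weight.

Let $V_L=e^{-it\mathcal A}V(0)$ and $V^j=\Pi_jV_L$. Each $V^j$ is a packet, and so is $LV^j$ when $j\notin\mathcal J_0$. Define
$$
V_c=\sum_{\Phi(0,0)\ne0}\frac{\Pi_lB_0(V^i,V^j)}{\sqrt{-1}\,\Phi(0,0)},\qquad V_a=V_L+V_c,
$$
where the sum is over triples in $\mathcal J^3$. We claim that
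$$
B(V_L,V_L)-(\partial_t+i\mathcal A)V_c=\varepsilon\mathcal R, \tag{4.3}
$$
where $\mathcal R$ is a finite sum of terms $\mathsf m(D)(V'V'')$ formed from components of packets.

To see this, freeze the symbols at frequency zero. On an input, the error is $\varepsilon$ times a packet. On the output, both $\lambda_l(D)-\lambda_l(0)$ and $\Pi_l(D)-\Pi_l(0)$ have the form $\sum\mathsf m_\nu(D)\partial_\nu$, and differentiating a packet gains $\varepsilon$. The quasilinear terms gain $\varepsilon$ for the same reason. Among the frozen terms, $V_c$ cancels those with $\Phi(0,0)\ne0$. Each remaining term vanishes by (1.2) or has a factor with index outside $\mathcal J_0$. This proves (4.3).

Each term of $V_c$ satisfies (4.2) with an additional factor $\mathfrak p(t)\le L^{-2}$. The perturbation $W=V-V_a$ satisfies $\Pi W=W$ and
$$
(\partial_t+i\mathcal A)W=F:=B(W,W)+2B(V_a,W)+R_a,\qquad R_a=\varepsilon\mathcal R+B(V_c,2V_L+V_c). \tag{4.4}
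$$

### 4.2 Energy estimates

**Proposition 4.1.** *There is $c_0>0$ with the following property. If $\mu$ is small and*
$$
\sup_{[0,t^*]}\|W\|_{W^{1,\infty}}+\int_0^{t^*}|(W,\nabla W)|_{L^\infty}\,dt\le c_0, \tag{4.5}
$$
*then, for $t\le t^*$, $s\in\mathbb R$ and every integer $m\ge0$,*
$$
\|P_nW\|_2\lesssim\mu L^{-1/2}w_n^{-5},\qquad\|(L\nabla)^mW\|_2\lesssim\mu L^{-1/2}, \tag{4.6}
$$
$$
\|\langle x\rangle^me^{is\mathcal A}W\|_2\lesssim L^{-1/2}(L+t+|s|)^m,\qquad\|\langle x\rangle^mP_ne^{is\mathcal A}W\|_2\lesssim w_n^{-4}(L+t+|s|)^m. \tag{4.7}
$$

*Proof.* We use a decreasing Gevrey radius, as in [LO]. Put
$$
M=e^{\varrho(t)\langle D\rangle^\sigma},\qquad\varrho(t)=6-C_1\int_0^t|\nabla V|_{L^\infty}\,ds,
$$
with $C_1$ fixed below. Since $\int|\nabla V_a|_{L^\infty}\lesssim\mu$, we have $5\le\varrho\le6$ when $c_0$ and $\mu$ are small.

By (3.1), $M(p+q)\le w_p^{3/4}M(q)$ for $|p|\le|q|$. For all $p,q$ we have $M(p+q)\le w_p^6M(q)$. Decomposition into unit cubes and almost orthogonality give
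$$
\|M(uu')\|_2\lesssim|u|_{L^\infty}\|Mu'\|_2+|u'|_{L^\infty}\|Mu\|_2,\qquad
\|M(uu')\|_2\lesssim\sum_pw_p^7\|P_pu\|_\infty\|Mu'\|_2 .
$$
We use the first bound when $u=W$ and the second when $u$ comes from $V_a$.

Next consider $[M,P_pu]\partial_\nu P_qW$. If $|p|>|q|/2$, the derivative costs $O(\min(\langle p\rangle,\langle q\rangle))$. The spare weight absorbs this, and the same product bounds hold.

If $|p|\le|q|/2$, regard the commutator as a bilinear multiplier acting on $(\nabla P_pu,MP_qW)$. Its symbol is
$$
\zeta_\nu M(\zeta)^{-1}\int_0^1\nabla M(\zeta+s\eta)\,ds .
$$
On the two cubes, this symbol and all its derivatives are $O(w_p\langle q\rangle^\sigma)$. The sum of these terms is therefore bounded in $H^{-\sigma/2}$ by $C|\nabla u|_{L^\infty}\|MW\|_{H^{\sigma/2}}$.

Write (4.4) as
$$
\partial_tW+\sum_\nu(A_\nu-B_\nu(V))\partial_\nu W+A_0W=B_0(W+2V_a,W)+\sum_\nu B_\nu(W)\partial_\nu V_a+R_a,
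$$
and let $E=(\mathsf S(V)MW,MW)$. The matrix $\mathsf S(V)-\mathrm{Id}$ is a small multiplier on $H^{\sigma/2}$. Derivatives of the coefficients, and the term containing $A_0$, contribute $O(\|V\|_{W^{1,\infty}}E)$. We obtain
$$
E'\le(C-C_1)|\nabla V|_{L^\infty}\|MW\|_{H^{\sigma/2}}^2+C\big(\mathfrak p+|(W,\nabla W)|_{L^\infty}\big)E+C\mu L^{-1/2}\mathfrak p\,E^{1/2}.
$$
As usual, the computation is first made with the weights frozen above a large frequency, which also justifies finiteness of the norms. Choose $C_1\ge C$. Since $E(0)^{1/2}\lesssim\mu L^{-1/2}$, Gronwall's inequality gives the first bound in (4.6).

For the second, apply $(L\nabla)^m$ and use Moser's estimates. The terms quadratic in $W$ are controlled by $\|W\|_{W^{1,\infty}}\|(L\nabla)^mW\|_2$. The bounds on $V_a$ and $R_a$ are unchanged by $L\nabla$. Gronwall's inequality applies again.

Finally, the weighted energy estimate for (4.1), induction on $m$, and $\int\|V\|_{W^{1,\infty}}\lesssim1$ give
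$$
\|\langle x\rangle^mV\|_2\lesssim L^{-1/2}(L+t)^m .
$$
The same bound holds for $V_a$. Differentiating $e^{is\mathcal A(\xi)}$ yields the first bound in (4.7). Interpolating that bound at order $5m$ with (4.6) yields the second. ∎

## 5 Long time stability: Part I

This section does not use Assumption 1.3.

### 5.1 The bootstrap

Choose $k_0$ with $\mu^{-1/2}\le2^{k_0}<2\mu^{-1/2}$. Put
$$
f(t)=e^{it\mathcal A}W(t),\qquad a_k=\mathcal N_{2^k}(F)\quad(k\ge k_0).
$$
All time intervals are truncated at $t^*$. We assume (4.5) and
$$
a_k\le\max(k,k_*)^{-\gamma},\qquad k_*=\lfloor\mu^{-1/(8\gamma)}\rfloor, \tag{5.1}
$$
where $\gamma$ is fixed below. The quantities in (4.5) and (5.1) are continuous in $t^*$, and the bounds hold for small $t^*$. By the continuation criterion for symmetrizable systems [M], it suffices to improve them.

Let $T=2^k$ with $k\ge k_0$, so that $L\le T^2$. For $W'$ on $[T,2T]$, define
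$$
\|W'\|_{(k)}=\sum_{|n|\le k^{2/\sigma}}w_n\|P_n(W',\nabla W')\|_{\mathcal X_T}.
$$
Every piece $W'$ of $W$ used below satisfies $\|\langle x\rangle P_nW'\|_2\lesssim w_n^{-4}T^2$, by (4.7). Input frequencies above $k^{2/\sigma}$ therefore contribute $O(T^Ce^{-k^2})=O(T^{-1})$, by Bernstein's inequality and (3.4). Lemma 3.3 gives
$$
\int_T^{2T}|(W',\nabla W')|_{L^\infty}\,dt\lesssim\|W'\|_{(k)}+T^{-1},\qquad
\mathcal N_T(B(W',W''))\lesssim\|W'\|_{(k)}\|W''\|_{(k)}+T^{-1}. \tag{5.2}
$$

By (4.2), (4.6) and (4.7), the source $F$ satisfies the hypothesis of Lemma 3.5. Together with Lemma 3.4, this gives an exponent $C_0\ge0$ such that, for $k_0\le k'\le k''\le k$,
$$
\|e^{-it\mathcal A}(f(2^{k''})-f(2^{k'}))\|_{(k)}+\|e^{-it\mathcal A}(f(t)-f(2^{k'}))\|_{(k)}
\lesssim k^{C_0}\Big(2^{-k'}+\sum_{m=k'}^ka_m\Big). \tag{5.3}
$$
Interpolation between (4.6) and (4.7) also gives
$$
|f(2^{k_0})|_{\mathcal Z}\lesssim\big(\mu L^{-1}(L+2^{k_0})\big)^{1/2}\lesssim\mu^{1/4}.
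$$
Hence $\|e^{-it\mathcal A}f(2^{k_0})\|_{(k)}\lesssim k^{C_0}\mu^{1/4}$. The exponent $C_0$ does not depend on $\gamma$. We fix
$$
\gamma=2C_0+4 .
$$

### 5.2 End of the proof for exponential times

Each term of $2B(V_a,W)+R_a$ has the form $\mathsf m(D)(uu')$, where $u$ satisfies the second bound in (4.2) and $|u'|_{L^2}\lesssim\mu L^{-1/2}$. Apply Lemma 3.2 with $r=r(T)\ge T^{1/2}$:
$$
\mathcal N_T\big(2B(V_a,W)+R_a\big)\lesssim(Tr)^{1/2}T^{1/2}\mathfrak p(T)\,\mu L^{-1/2}=\frac{\mu T}{Lr}\le\mu .
$$
Thus the $O(1)$ size of the original data enters only through the Gronwall constant of Proposition 4.1.

For $k\le k_*$, the preceding bounds and $\mu^{1/4}\le k_*^{-2\gamma}$ give $\|W\|_{(k)}\lesssim k_*^{C_0+1-\gamma}$. By (5.2),
$$
a_k\lesssim\mu^{1/2}+k_*^{2C_0+2-2\gamma}\lesssim k_*^{-\gamma-2}.
$$
Using (4.6) on the initial interval, we also obtain
$$
\int_0^{2^{k_*+1}}|(W,\nabla W)|_{L^\infty}\,dt\lesssim\mu2^{k_0}+k_*^{C_0+2-\gamma}.
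$$
The supremum in (4.5) is $O(\mu)$ by (4.6). All bootstrap assumptions improve for small $\mu$, so $V$ exists up to time $2^{k_*+1}$.

In the original variables this time exceeds $\exp(\varepsilon^{-c})$ for some $c>0$. The second bound in (4.6), together with the bound on $V_c$, is (1.3). This proves the first part of Theorem 1.4.

## 6 Long time stability: Part II

We now impose Assumption 1.3.

### 6.1 Singular localization

**Proposition 6.1.** *There is $\kappa\in(0,1/4]$ such that the following holds. If $\widehat g,\widehat g'$ are supported in $|\xi|\le\Lambda$ and $I\subset[T,2T]$ is an interval, then*
$$
\Big\|\int_Ie^{it\mathcal A}\Pi P_nB(e^{-it\mathcal A}\Pi g,e^{-it\mathcal A}\Pi g')\,dt\Big\|_T
\lesssim\Lambda^CT^{-\kappa}\|\langle x\rangle^{11}g\|_2\|\langle x\rangle^{11}g'\|_2 .
$$

*Proof.* Normalize the two weighted norms to one, so that $\widehat g,\widehat g'$ are bounded in $C^9$. We omit powers of $\Lambda$ and the bounded operator $P_n$. For each triple of branches, we must estimate the function $G$ given by
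$$
\widehat G(\xi)=\int_I\int(e^{it\Phi}a)(\eta,\xi-\eta)\,d\eta\,dt,\qquad a=b(\eta,\zeta)\big(\widehat g(\eta),\widehat g'(\zeta)\big).
$$
Lemma 3.1(iii) gives $\|G\|_2\lesssim T^{-1/2}$.

In $\nabla_\xi\widehat G$, the derivative of $a$ contributes $O(T^{-1/2})$. The other term has amplitude $it\,a\nabla_\zeta\Phi$. As in [LZ], split at a small level $h$ of the phase:
$$
a\nabla_\zeta\Phi=a_{in}+a_{out},\qquad a_{in}=\chi_0(\Phi/h)\,a\nabla_\zeta\Phi .
$$
Lemma 2.1 gives $\|a_{in}^\sharp\|_2\lesssim h^\alpha$, while $\|a_{in}\|_{C^8}\lesssim h^{-8}$. By Lemma 3.1(iii), this part contributes
$$
O\big(T^{1/2}(h^\alpha+T^{-1}h^{-8})\big).
$$

For $a_{out}$, integrate in time using
$$
te^{it\Phi}=\partial_t\Big[e^{it\Phi}\Big(\frac t{i\Phi}+\frac1{\Phi^2}\Big)\Big].
$$
Both $a_{out}/\Phi$ and $a_{out}/\Phi^2$ are $O(h^{-10})$ in $C^8$. The boundary terms contribute $O(T^{-1/2}h^{-10})$.

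Taking $h=T^{-1/20}$ gives $\|xG\|_2\lesssim T^{1/2-\alpha/20}$. Now (3.3) proves the proposition with $\kappa=\alpha/40$, where $\alpha$ is the smallest exponent among all triples. ∎

### 6.2 Splitting by the time of emission

Let $k>k_*$ and $T=2^k$. Set
$$
k_2=\lfloor\kappa k/52\rfloor,\qquad k_1=\lfloor k_2/24\rfloor .
$$
Since $k_*\gg\log(1/\mu)$, we have $k_1\ge k_0$ and $2^{k_1}\ge L$.

On $[T,2T]$, write $W=W_1+W_2+W_3$, where
$$
e^{it\mathcal A}W_1=f(2^{k_1}),\qquad e^{it\mathcal A}W_2=f(2^{k_2})-f(2^{k_1}),\qquad e^{it\mathcal A}W_3=f(t)-f(2^{k_2}).
$$
The functions $V_1=V_L+W_1$ and $V_2=V_1+W_2$ are free waves. By (4.7) and (3.2), for $\iota=1,2$,
$$
\|\langle x\rangle^mP_ne^{it\mathcal A}V_\iota\|_2\lesssim w_n^{-4}2^{mk_\iota},\qquad
\|\langle x/T\rangle P_nV_\iota\|_\infty\lesssim w_n^{-3}T^{-3/2}2^{3k_\iota}. \tag{6.1}
$$
The source $F=B(V,V)-(\partial_t+i\mathcal A)V_c$ is the sum of
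$$
\begin{aligned}
F_1&=B(V_2,V_2)-(\partial_t+i\mathcal A)V_c,\\
F_2&=2B(V_1,W_3)+B(V_c,2V-V_c),\\
F_3&=B(2W_2+W_3,W_3).
\end{aligned}
$$

**The term $F_1$.** Proposition 6.1 and (6.1) give
$$
\sum_nw_n\sup_I\Big\|\int_Ie^{it\mathcal A}P_nF_1\,dt\Big\|_T\lesssim T^{-\kappa}2^{22k_2}.
$$
Here the corrector gives only boundary terms, of size $O(T^{1/2}\mathfrak p(T))=O(L/T)$. On the other hand, (3.4), (4.3) and (6.1) give
$$
\sum_nw_n\int_T^{2T}\|e^{it\mathcal A}P_nF_1\|_T\,dt\lesssim2^{3k_2}.
$$
An $\ell^2$ norm is at most the geometric mean of the $\ell^\infty$ and $\ell^1$ norms. Therefore
$$
\mathcal N_T(F_1)\lesssim T^{-\kappa/2}2^{13k_2}\le T^{-\kappa/4}.
$$

**The term $F_2$.** By (3.3),
$$
|W_3|_{L^2}\le\sum_{m\ge k_2}2^{-m/4}a_m\lesssim2^{-k_2/4}.
$$
As in Section 5.1, we discard frequencies above $k^{2/\sigma}$, after which a derivative costs a power of $k$. By (3.4), (6.1) and the bounds on $V_c$,
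$$
\mathcal N_T(F_2)\lesssim k^C2^{3k_1-k_2/4}+T^{3/2}\mathfrak p(T)^2+T^{-1}\lesssim k^C2^{-k_2/8}.
$$

**The term $F_3$.** Since $k_1$ is comparable to $k$, (5.1) and (5.3) give
$$
\|W_2\|_{(k)}+\|W_3\|_{(k)}\lesssim k^{C_0+1-\gamma}.
$$
By (5.2), $\mathcal N_T(F_3)\lesssim k^{-\gamma-2}$.

### 6.3 End of the proof

Adding the three estimates gives $a_k\lesssim k^{-\gamma-2}$ for $k>k_*$. This improves (5.1) when $\mu$ is small. The bounds (6.1) also hold for $W_1$, so
$$
\int_T^{2T}|(W,\nabla W)|_{L^\infty}\,dt\lesssim T^{-1/2}2^{3k_1}+k^{C_0+1-\gamma}.
$$
The sum over $k>k_*$ tends to zero with $\mu$. Thus (4.5) improves as well, and the solution is global.

Proposition 4.1 now gives (1.3) for all times. The integral $\int\|U\|_\infty dt$ is invariant under the rescaling, so it is bounded by (4.2) and (4.5). Since $\sum2^{-k/4}a_k<\infty$, the profile $f$ converges in $L^2$. By (4.6), it converges in every $H^s$. Finally, $V_c$ tends to zero in these spaces. Theorems 1.4 and 1.5 follow. ∎

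## 7 Examples and applications

### 7.1 Anisotropic Klein–Gordon systems

Let $m_a>0$, and let $G_a$ be symmetric positive definite $3\times3$ matrices. Consider the finite system
$$
\varepsilon^2\partial_t^2u_a-\operatorname{div}(G_a\nabla u_a)+\frac{m_a^2}{\varepsilon^2}u_a=Q_a(U)+\varepsilon^2\sum_{b,p,q}h_{ab}^{pq}(U)\partial_p\partial_qu_b, \tag{7.1}
$$
where
$$
U=\big(\varepsilon G_a^{1/2}\nabla u_a,\ \varepsilon^2\partial_tu_a,\ m_au_a\big)_a .
$$
The $Q_a$ are arbitrary quadratic forms, and $h_{ab}^{pq}=h_{ba}^{qp}$ are arbitrary linear forms.

**Theorem 7.1.** *System (7.1) satisfies Assumptions 1.1 and 1.3. In particular, for $\varepsilon=1$, small data in $\mathcal G$ give global scattering solutions.*

*Suppose also that no relation $m_c=m_a+m_b$ holds, and that the real data $u_a(0)$, $\varepsilon^2\partial_tu_a(0)$ are bounded in $\mathcal G$. Then the solution is global for small $\varepsilon$, and (1.3) holds for all times. Moreover,*
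$$
\big\|u_a(t)-\operatorname{Re}\big(e^{-im_at/\varepsilon^2}g_a(t)\big)\big\|_{H^s}\le C_s(\varepsilon+\varepsilon^2t),
$$
*where*
$$
2im_a\partial_tg_a+\operatorname{div}(G_a\nabla g_a)=0,\qquad g_a(0)=u_a(0)+i\varepsilon^2\partial_tu_a(0)/m_a .
$$

This includes the quadratic equation of [LZ] in dimension three.

*Proof.* The unknown $U$ solves (1.1), with eigenvalues $0$ and $\pm(m_a^2+\xi\cdot G_a\xi)^{1/2}$. Let $\mathcal J$ consist of the nonzero branches. The data and the nonlinearity are orthogonal to the zero branch. A symmetrizer is $\operatorname{diag}(\mathrm{Id}+H,\mathrm{Id},\mathrm{Id})$, where $H_{ab}=G_a^{-1/2}h_{ab}G_b^{-1/2}$. This verifies Assumption 1.1.

To verify Assumption 1.3, give each mass the sign of its branch, and put $p_a(v)=1-v\cdot G_a^{-1}v$. The wave with group velocity $v$ has
$$
\lambda_a=m_a/\sqrt{p_a},\qquad\eta=\lambda_aG_a^{-1}v .
$$
A resonance of branches $a,b$ with branch $c$ implies
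$$
m_a^2\frac{p_{aa}}{p_a}+m_b^2\frac{p_{bb}}{p_b}+2m_am_b\frac{p_{ab}}{\sqrt{p_ap_b}}=m_c^2,\qquad
p_{ab}=1-G_a^{-1}v\cdot G_cG_b^{-1}v .
$$

Suppose this holds on a set of positive measure. By analyticity it holds throughout the convex set $\{p_a>0,\ p_b>0\}$. Since $p_{ab}(0)=1$, the function $\sqrt{p_ap_b}$ is rational. The polynomials $p_a,p_b$ are irreducible, so $p_a=p_b$ and $G_a=G_b$.

The identity becomes $(m_a+m_b)^2p_{aa}=m_c^2p_a$. Evaluating at $0$ shows that $p_{aa}=p_a$, so $G_c=G_a$. At every resonance of this triple, the output velocity is then
$$
G_c(\eta+\zeta)/(\lambda_a+\lambda_b)=v .
$$
Such a triple has no opaque velocity. Every other triple has only a null set of them.

If no mass relation holds, (1.2) is vacuous with $\mathcal J_0=\mathcal J$. The last estimate follows from (1.3) and Taylor expansion of the dispersion relation. ∎

### 7.2 An a priori bound for positive sources

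The next lemma uses the test function method, with the averaging of cutoffs introduced in [IS]. Our test function is the free Schrödinger evolution of a smoothed Coulomb potential. Its real part is positive.

**Lemma 7.2.** *Let $0\le\varepsilon\le1$, $\ell\ge4$ and $\mathcal L=\varepsilon^2\partial_t^2-2i\partial_t-\Delta$. Suppose that $z\in C([0,4\ell^4];L^2)$ is a weak solution of $\mathcal Lz=F$, where $F$ is integrable and $F\ge|z|^2$. Suppose also that $\|z(0)\|_1+\varepsilon^2\|\partial_tz(0)\|_1\le1$. Then, with $\mathcal D=\ell^2+t+|x|^2$,*
$$
\iint_{\mathcal D\le\ell^3}F\,\mathcal D^{-1/2}\,dx\,dt\le C, \tag{7.2}
$$
*where $C$ is an absolute constant.*

*Proof.* Put
$$
\tau=\ell^2+it,\qquad E(w)=\int_0^we^{-s^2}ds,\qquad\varphi=|x|^{-1}E\big(|x|/\sqrt{2\tau}\big).
$$

We first check positivity. On the rays $\arg w=\pm\pi/4$,
$$
\operatorname{Re}E(w)=\int_0^{|w|^2}\frac{\cos(y-\pi/4)}{2\sqrt y}\,dy>0 .
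$$
Indeed, the first positive lobe exceeds $\sqrt\pi/2$, the next lobe has size at most $(3\pi/4)^{-1/2}$, and the later lobes decrease.

In the sector $|\arg w|\le\pi/4$, the function $E$ tends uniformly to $\sqrt\pi/2$ at infinity, and $E(w)=w+O(w^3)$ at zero. The minimum principle gives $\operatorname{Re}E\approx|E|\approx\min(|w|,1)$. Hence
$$
\operatorname{Re}\varphi\approx|\varphi|\approx\mathcal D^{-1/2}.
$$

Direct differentiation gives
$$
\partial_t\varphi=-i(2\tau)^{-3/2}e^{-|x|^2/(2\tau)},\qquad2i\partial_t\varphi+\Delta\varphi=0,
$$
and
$$
|\nabla\varphi|\lesssim\mathcal D^{-1/2}|\tau|^{-1/2},\qquad|\partial_t^2\varphi|\lesssim\ell^{-2}|\tau|^{-3/2}.
$$

For $s\le2\log\ell$, let
$$
\theta_s=\chi_0(e^{-s}\mathcal D^{1/2}),\qquad\Omega_s=\{e^s\le\mathcal D^{1/2}\le2e^s\}.
$$
Then
$$
|\mathcal L(\varphi\theta_s^4)|\lesssim\theta_s^4\ell^{-2}|\tau|^{-3/2}+\mathbf 1_{\Omega_s}\theta_s^2e^{-2s}|\tau|^{-1/2}.
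$$
The two errors satisfy
$$
\iint_{\mathcal D\le4\ell^4}\ell^{-4}|\tau|^{-3}\mathcal D^{1/2}\lesssim1,\qquad
\iint_{\Omega_s}e^{-4s}|\tau|^{-1}\mathcal D^{1/2}\lesssim\log\ell .
$$

Define
$$
J(s)=\iint F\theta_s^4\operatorname{Re}\varphi,\qquad
Y(s)=\int_{-\infty}^s\Big(\iint_{\Omega_{s'}}F\theta_{s'}^4\operatorname{Re}\varphi\Big)ds' .
$$
Test the equation against $\varphi\theta_s^4$ and take real parts. The initial terms are $O(1)$. Cauchy–Schwarz and $|z|^2\le F$ give
$$
J\lesssim1+J^{1/2}+(Y'\log\ell)^{1/2}.
$$
The cutoffs increase with $s$, and each point belongs to $\Omega_s$ for an interval of $s$ of length $\log2$. Thus $Y\le J$, and
$$
Y\le C_2+C_2(Y'\log\ell)^{1/2}.
$$

Put $s_1=\frac32\log\ell$. If $Y(s_1)\ge2C_2$, then $Y'\ge Y^2/(4C_2^2\log\ell)$ on $[s_1,2\log\ell]$. Integrating gives $Y(s_1)\le8C_2^2$. So $Y(s_1)$ is bounded in either case. By Fubini's theorem, it dominates a fixed positive multiple of the integral in (7.2). ∎

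We will use the following consequence. Suppose that, for some $K\ge1$ and $m_0>0$,
$$
\int_t^{t+1}\int_{|x|\le Kt}F\ge m_0\qquad(\ell\le t\le\ell^{3/2}).
$$
Summing (7.2) over unit intervals with $\ell\le t\le\ell^{3/2}/(3K)$ gives
$$
m_0\log\ell\le C_K\qquad\text{for $\ell$ large in terms of }K. \tag{7.3}
$$

### 7.3 Proof of Theorem 1.6

**Part (i).** Use the unknowns $(\varepsilon\nabla u,\varepsilon^2\partial_tu,3u)$, together with the real and imaginary parts of $(\varepsilon\nabla z,\varepsilon^2\partial_tz-iz,z)$. System (1.4) takes the semilinear form (1.1). Its dispersive branches are
$$
\pm\sqrt{9+|\xi|^2},\qquad\pm(\langle\xi\rangle-1),\qquad\pm(\langle\xi\rangle+1).
$$
The remaining branches $0,\pm1$ are orthogonal to the data and to the nonlinearity.

Let $\mathcal J_0$ consist of the first two branches. Their polarization vectors $e$ at $\xi=0$ have no gradient component and no $z$ component, so $B_0(e,\cdot)=0$. This proves (1.2) and strong transparency. Theorem 1.4 gives the lower bound on $T_\varepsilon$.

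For the upper bound, note that $\widehat u=\cos(t\Omega)\widehat u_0$, where $\Omega=\varepsilon^{-2}\sqrt{9+\varepsilon^2|\xi|^2}$. We have $\Omega\ge3$ and $|\nabla\Omega|\le|\xi|$. Therefore
$$
\int_t^{t+1}\|\nabla u\|_2^2\ge\tfrac13\|\nabla u_0\|_2^2,\qquad\|x\nabla u(t)\|_2\lesssim1+t .
$$
For $K$ large and independent of $\varepsilon$, the source $F=|z|^2+\varepsilon^2|\nabla u|^2$ satisfies the hypothesis of (7.3) with $m_0\approx\varepsilon^2$. If $T_\varepsilon>4\ell^4$, we conclude that $\log\ell\lesssim\varepsilon^{-2}$.

The resonance responsible is optical rectification. Waves on the branches $\pm(\langle\xi\rangle-1)$, with frequencies $\eta$ and $-\eta$, travel together and force the zero frequency for every $\eta$.

**Part (ii).** Here $\varepsilon=0$. By the $L^2$ theory [T], the solution exists and satisfies $\|z(t)\|_2\lesssim\mu$ for $t\le c\mu^{-4}$. Suppose its lifespan exceeds $4\ell^6$, with $\ell\ge\mu^{-3}$. We show that a mass comparable to $\mu^2$ persists in a cone.

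Choose $\omega_0$ with $\widehat\omega_0\in C_c^\infty$ and $(\psi,\omega_0)=1$. Put
$$
\omega=\chi_0\Big(\frac{|x|}{K(1+t)}\Big)e^{it\Delta/2}\omega_0 .
$$
For large $K$, stationary and non-stationary phase give $|(\psi,\omega(0))|\ge3/4$ and
$$
\|\omega\|_2\lesssim1,\qquad\|\omega\|_\infty\lesssim(1+t)^{-3/2},\qquad\|\mathcal L\omega\|_2\lesssim K^{-1}(1+t)^{-3}.
$$
Set $m(t)=\int_{|x|\le2K(1+t)}|z|^2$. The equation gives
$$
\Big|\frac d{dt}(z,\omega)\Big|\lesssim\frac{m(t)}{(1+t)^{3/2}}+\frac{m(t)^{1/2}}{K(1+t)^3}.
$$
The integral of the right side over $[0,\mu^{-3}]$ is $O(\mu^2+\mu/K)$.

For $\mu^{-3}\le T\le\ell^{3/2}$, apply Lemma 7.2 with $T$ in place of $\ell$. It gives $\int_T^{2T}m\lesssim KT$. The remaining integral, up to time $2\ell^{3/2}$, is therefore $O(K\mu^{3/2})$.

Fix $K$ large, and then take $\mu$ small. We obtain $|(z,\omega)|\ge\mu/2$, and hence $m(t)\gtrsim\mu^2$, on $[0,2\ell^{3/2}]$. By (7.3), with $6K$ in place of $K$, we have $\log\ell\lesssim\mu^{-2}$. This proves the upper bound. ∎
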